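\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand\Z{{\mathbb Z}}
\newcommand\N{{\mathbb N}}
\newcommand\Q{{\mathbb Q}}
\newcommand\C{{\mathbb C}}
\newcommand\Out{\mathsf{Out}}
\newcommand\Aut{\mathsf{Aut}}
\DeclareMathOperator\MCG{\mathcal{MCG}}
\DeclareMathOperator\IA{IA}
\DeclareMathOperator\GL{GL}
\DeclareMathOperator\SL{SL}
\DeclareMathOperator\PSL{PSL}
\DeclareMathOperator\Hom{Hom}
\newcommand\A{\mathcal A}
\newcommand\B{\mathcal B}
\newcommand\cS{\mathcal S}
\newcommand\T{\mathcal T}
\newcommand\D{\mathcal D}
\newcommand\m{\mathfrak m}
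\newcommand\eps{\varepsilon}
\newcommand\ee{\mathbf e}
\newcommand\from\colon
\newcommand\ser[1]{\langle #1\rangle}
\newcommand\abs[1]{\left|#1\right|}
\newcommand\norm[1]{\left\|#1\right\|}

\title{A Hilbert basis theorem for $\Out(F_n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that $\Out(F_n)$ is equationally Noetherian: every system of equations over $\Out(F_n)$ in finitely many unknowns is equivalent to a finite subsystem. Consequently every sequence of surjections between finitely generated subgroups of $\Out(F_n)$ stabilizes, and all homomorphisms from a given finitely generated group to $\Out(F_n)$ factor through finitely many limit groups.

The theorem also holds for mapping class groups, for $\Aut(F_n)$, for the automorphism group of any finitely generated linear group in characteristic zero, and for finitely generated groups of polynomial automorphisms of $\C^d$. The main step is a basis theorem for $p$-adic analytic partial differential equations of infinite order.
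\end{abstract}

\section{Introduction}

The theory of subgroups of $\Out(F_n)$ has been guided by theorems about linear groups. Bestvina, Feighn and Handel proved the Tits alternative \cite{BFH1,BFH2}, establishing along the way an analogue of Kolchin's theorem on unipotent groups. Handel and Mosher proved a relative Kolchin theorem \cite{HM2}, which is one of the foundations of their decomposition theory for subgroups \cite{HM}. These results cannot be deduced from their linear models, because $\Out(F_n)$ is not linear when $n \ge 4$ \cite{FP}.

This paper concerns a finiteness property of linear groups which has so far had no counterpart in $\Out(F_n)$. An \emph{equation} over a group $G$ in $r$ unknowns is an element $w$ of the free product $G * F_r$, and a \emph{solution} is a tuple $g \in G^r$ such that $w(g)=1$. The group $G$ is \emph{equationally Noetherian} if, for every $r$, every set of equations in $r$ unknowns has the same solutions as one of its finite subsets. In other words, solution sets generate a Noetherian ``Zariski topology'' on $G^r$. Hilbert's basis theorem, applied to matrix entries, gives the following.

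\begin{theorem*}[The linear case \cite{Bryant,Guba,BMRe}]
Every linear group over a field is equationally Noetherian.
\end{theorem*}

Our main result is that the same conclusion holds for $\Out(F_n)$.

\begin{theorem}[The basis theorem for $\Out(F_n)$]\label{ThmMain}
For every $n$, the group $\Out(F_n)$ is equationally Noetherian.
\end{theorem}

The theorem can also be stated in terms of homomorphisms. Let $\Gamma$ be a finitely generated group. A sequence of homomorphisms $\rho_i \from \Gamma \to \Out(F_n)$ is \emph{convergent} if each element of $\Gamma$ is killed either by all but finitely many $\rho_i$ or by only finitely many. Every sequence has a convergent subsequence. The elements of the first kind form the \emph{stable kernel} $N$, and $\Gamma/N$ is called a \emph{limit group over $\Out(F_n)$}.

\begin{theorem}\label{ThmSequences}
If $\Gamma$ is finitely generated and $\rho_i \from \Gamma \to \Out(F_n)$ is a convergent sequence with stable kernel $N$, then all but finitely many $\rho_i$ factor through $\Gamma/N$.
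\end{theorem}

\begin{proof}[Proof that Theorems~\ref{ThmMain} and~\ref{ThmSequences} are equivalent]
The argument is standard (compare \cite{GH}). Assume Theorem~\ref{ThmMain}. Write $\Gamma$ as a quotient of $F_r$, and regard the preimage of $N$ as a set of equations. An equivalent finite subset is killed by $\rho_i$ for all large $i$, and hence so is $N$.

If Theorem~\ref{ThmMain} fails, there are equations $w_1,w_2,\ldots$ in $r$ unknowns and tuples $g_1,g_2,\ldots$ such that $g_i$ solves $w_1,\ldots,w_i$ but not $w_{i+1}$. Each $g_i$ defines a homomorphism to $\Out(F_n)$ from the finitely generated group $\Out(F_n) * F_r$. The stable kernel of a convergent subsequence contains every $w_j$, so no term of the subsequence kills it.
\end{proof}

\begin{corollary}\label{CorLimit}
The following hold for every $n$.
\begin{enumerate}
\item In any sequence of surjections $H_1 \to H_2 \to \cdots$ between finitely generated subgroups of $\Out(F_n)$, all but finitely many maps are isomorphisms.
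\item Every finitely generated group $\Gamma$ is a quotient of a finitely presented group $\widehat\Gamma$ such that each homomorphism $\widehat\Gamma \to \Out(F_n)$ factors through $\Gamma$.
\item There are only countably many limit groups over $\Out(F_n)$. Every finitely generated group $\Gamma$ has finitely many quotients which are limit groups and such that each homomorphism $\Gamma \to \Out(F_n)$ factors through one of them.
\item Every limit group over $\Out(F_n)$ either is virtually abelian or contains $F_2$.
\end{enumerate}
\end{corollary}

\subsection*{Automorphism groups of rings}

We deduce Theorem~\ref{ThmMain} from the following theorem, applied to the ring of $\SL_2$ trace functions of $F_n$.

\begin{theorem}\label{ThmRings}
Let $B$ be a finitely generated commutative ring which is reduced and whose additive group is torsion free. Then $\Aut(B)$ is equationally Noetherian.
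\end{theorem}

\begin{corollary}\label{CorList}
Each of the following groups is equationally Noetherian:
\begin{enumerate}
\item $\Aut(G)$, where $G$ is a finitely generated linear group over a field of characteristic zero, for example a free group or a right-angled Artin group;
\item the mapping class group of an orientable surface of finite type;
\item a finitely generated group of automorphisms of an affine variety over a field of characteristic zero;
\item an extension $1 \to G \to E \to Q \to 1$ in which $G$ is as in (1) and has trivial center, and $Q$ is equationally Noetherian.
\end{enumerate}
\end{corollary}

Finite generation is needed in (3). If $\zeta_j$ is a primitive $2^j$-th root of unity, then $(x,y) \mapsto (x,y+x^{2^k})$ commutes with $(x,y) \mapsto (\zeta_j x,y)$ exactly when $j \le k$. So the full group of polynomial automorphisms of $\C^2$ has an infinite descending chain of centralizers.

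The idea of the proof is as follows. When $B$ is a domain, a finite index subgroup of $\Aut(B)$ acts faithfully on a $p$-adic polydisc by analytic maps close to the identity. Taylor's formula expresses a composition of such maps as a convergent power series in the maps and all of their derivatives. An equation over the group thus becomes a system of nonlinear partial differential equations of infinite order. Theorem~\ref{ThmBasis} says that any set of such differential equations is equivalent to a finite subset. Its proof uses an ultrafilter and Zorn's lemma, and gives no bound on the size of that subset.

\paragraph{Relation to earlier work.}
For groups of geometric origin, the Noetherian property has usually been proved by means of actions on $\mathbb R$-trees and shortening arguments. This was done for torsion free hyperbolic groups by Sela \cite{Sela}, for all hyperbolic groups by Reinfeldt and Weidmann \cite{RW}, for groups hyperbolic relative to equationally Noetherian subgroups by Groves and Hull \cite{GH}, and for $3$-manifold groups by Groves, Hull and Liang \cite{GHL}. The last three authors have also announced the result for mapping class groups. The closest result we know concerning automorphisms of free groups is the theorem of Kudlinska and Valiunas \cite{KV} that the groups $F_n \rtimes \Z$ are equationally Noetherian; for $n \ge 2$ this is the case $G=F_n$, $Q=\Z$ of Corollary~\ref{CorList}~(4). Centralizers, which are the simplest solution sets in $\Out(F_n)$, are studied in \cite{AGHW}.

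Several ingredients of our proof come from elsewhere. The passage from groups to finitely generated rings is due to Bass and Lubotzky \cite{BL}. The action on a polydisc is the $p$-adic method of Bell \cite{Bell} and of Cantat and Xie \cite{CX}. Theorem~\ref{ThmBasis} is an analytic counterpart of the Ritt--Raudenbush basis theorem for differential polynomials \cite{Ritt,Kolchin}. The technique of dividing by a dominant coefficient and then applying Weierstrass division comes from Denef and van den Dries \cite{DvdD}; see also \cite{CL}. Section~\ref{SectionHensel} contains a version of the differential Hensel lemma of Scanlon \cite{Scanlon}. Finally, we lower the multiplicity of an equation by recentering at a zero of one of its partial derivatives. This is the Tschirnhaus device from resolution of singularities, which is used for ordinary differential polynomials in \cite{ADH}.

\paragraph{Description of the contents.}
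Section~\ref{SectionPrelim} fixes notation. Section~\ref{SectionReduction} states Theorem~\ref{ThmBasis} and derives from it all of the results above. Section~\ref{SectionSystems} reduces Theorem~\ref{ThmBasis} to Proposition~\ref{PropExtension}, which is proved by induction on the number of derivations. The base case is in Section~\ref{SectionBase}, and the inductive step is in Sections~\ref{SectionHensel} and~\ref{SectionStep}. No train track theory is needed.

\setcounter{tocdepth}{2}
\tableofcontents

\section{Preliminaries}\label{SectionPrelim}

\subsection{Equationally Noetherian groups}

\begin{fact}[\cite{BMRe,BMRo}]\label{FactClosure}
The class of equationally Noetherian groups is closed under passing to subgroups, finite direct products, and finite index overgroups.
\end{fact}

\begin{proof}
The first two assertions are immediate. For the third, we may assume that the equationally Noetherian subgroup $G_0<G$ is normal. Let $T$ be a transversal and let $W$ be a set of equations over $G$. It suffices to find, for each $t \in T^r$, a finite subset of $W$ with the same solutions of the form $(t_1h_1,\ldots,t_rh_r)$, $h_j \in G_0$. If $w(t) \notin G_0$ for some $w \in W$, then $w$ alone has no such solution. Otherwise each $w(t_1h_1,\ldots,t_rh_r)$ can be rewritten as an equation over $G_0$ in the finitely many unknowns $sh_js^{-1}$, $s \in T$, and the hypothesis on $G_0$ applies.
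\end{proof}

\subsection{Restricted power series}

Let $p$ be an odd prime. Let $\Lambda$ be the completed ring of integers of the maximal unramified extension of $\Q_p$. It is a complete discrete valuation ring of characteristic zero, with maximal ideal $p\Lambda$ and infinite residue field.

Let $A$ be a $p$-adically complete ring without $p$-torsion, and let $X$ be a countable set of variables. We write $A\ser X$ for the $p$-adic completion of $A[X]$. Its elements are the series $\sum_\mu a_\mu X^\mu$ such that, for each $N$, all but finitely many $a_\mu$ lie in $p^NA$. We use the following properties without comment.
\begin{itemize}
\item Modulo $p^N$, each series is a polynomial, and so involves only finitely many variables.
\item Arbitrary elements of a $p$-adically complete $A$-algebra can be substituted for the variables. In particular, series can be composed.
\item Translating each variable by an element of $A$ gives an automorphism of $A\ser X$.
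\end{itemize}

\subsection{Differential valuation rings}

\begin{definition}
A \emph{differential valuation ring} is a complete discrete valuation ring $V \supset \Lambda$ with maximal ideal $pV$, together with $d \ge 0$ commuting $\Lambda$-linear derivations $\delta_1,\ldots,\delta_d \from V \to V$. We set $\partial_l = p\,\delta_l$.
\end{definition}

Write $\abs{\,\cdot\,}$ for the absolute value on $V$. For $F \in V\ser X$, let $\norm F$ be the largest absolute value of a coefficient. This norm records the largest power of $p$ dividing $F$, so it is invariant under translation of the variables. Write $\deg\alpha$ for the sum of the entries of a multi-index $\alpha$, and $\ee_l$ for the unit multi-indices. Each $\delta_l$ preserves the ideals $p^NV$, and so
\begin{equation}\label{EqContract}
\abs{\partial^\alpha a} \le \abs p^{\deg\alpha}\abs a \qquad (a \in V,\ \alpha \in \N^d).
\end{equation}

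Consider variables $Y=(Y_{j,\alpha})$, where $1 \le j \le m$ and $\alpha \in \N^d$. For $F \in V\ser Y$ and $y \in V^m$, let $F[y] \in V$ be the result of substituting $\partial^\alpha y_j$ for $Y_{j,\alpha}$. The \emph{total derivative} $D_l$ is the derivation of $V\ser Y$ which extends $\partial_l$ and sends $Y_{j,\alpha}$ to $Y_{j,\alpha+\ee_l}$. It satisfies $(D_lF)[y]=\partial_l(F[y])$. The same construction with countably many indices $j$ gives the \emph{chain rule}: for $F \in \Lambda\ser X$, the derivative $\partial^\alpha(F(b))$ is obtained by substituting the derivatives of the entries of $b$ into a series over $\Lambda$ which depends only on $F$ and $\alpha$. The chain rule holds equally for commuting $\Lambda$-linear derivations of any $p$-adically complete $\Lambda$-algebra.

\section{Reducing Theorems~\ref{ThmMain} and~\ref{ThmRings} to Theorem~\ref{ThmBasis}}
\label{SectionReduction}

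This section derives the results of the introduction from the following statement, whose proof occupies the rest of the paper.

\begin{theorem}[The analytic basis theorem]\label{ThmBasis}
Let $V$ be a differential valuation ring and let $Y=(Y_{j,\alpha})$, where $1 \le j \le m$ and $\alpha \in \N^d$. Every nonempty subset $S \subset V\ser Y$ has a finite subset $S_0$ such that
$$\abs{F[y]} \le \max_{G \in S_0}\abs{G[y]} \qquad\text{for all } F \in S \text{ and all } y \in V^m.$$
\end{theorem}

Let $x=(x_1,\ldots,x_d)$, and let $\D=\D(p,d)$ be the set of maps $x+p^2u(x)$ with $u \in \Z_p\ser x^d$. It is closed under composition. The map $v \mapsto -u(x+p^2v)$ is a contraction of $\Z_p\ser x^d$, and its fixed point gives a right inverse $x+p^2v$ of $x+p^2u$. Thus $\D$ is a group.

\begin{proposition}\label{PropDiff}
The group $\D$ is equationally Noetherian.
\end{proposition}

\begin{proof}
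Let $V$ be the completion of the localization of $\Lambda[x]$ at the prime ideal $(p)$, with $\delta_l=\partial/\partial x_l$. This is a differential valuation ring containing $\Z_p\ser x$. By Taylor's formula,
\begin{equation}\label{EqTaylor}
(x+p^2u)\circ(x+p^2v) \;=\; x+p^2\Bigl(v+\sum_\alpha \frac{p^{\deg\alpha}}{\alpha!}\,(\partial^\alpha u)\,v^\alpha\Bigr).
\end{equation}
Since $p$ is odd, the exponent of $p$ in $\alpha!$ is at most $\frac12\deg\alpha$. The coefficients $p^{\deg\alpha}/\alpha!$ therefore lie in $\Z_p$ and tend to zero.

Given $f=(f_1,\ldots,f_r) \in \D^r$, let $y \in V^{2rd}$ list the components of the maps $(f_j^{\pm1}-x)/p^2$. We claim that for each $w \in \D * F_r$ there is $F_w \in V\ser Y^d$, independent of $f$, such that
$$w(f)=x+p^2F_w[y].$$
If $w$ is a single letter, the components of $F_w$ are variables or constants. For a product, \eqref{EqTaylor} shows that we may take
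$$F_{ww'}=F_{w'}+\sum_\alpha \frac{p^{\deg\alpha}}{\alpha!}\,(D^\alpha F_w)\,F_{w'}^\alpha.$$
This proves the claim. Given a set $W$ of equations, apply Theorem~\ref{ThmBasis} to the set of all components of the $F_w$, $w \in W$. The finitely many equations that contribute to $S_0$ imply all the others.
\end{proof}

The next lemma is a form of the constructions in \cite{BL,Bell,CX}.

\begin{lemma}\label{LemmaEmbed}
If $B$ is a finitely generated integral domain of characteristic zero, then a finite index subgroup of $\Aut(B)$ embeds in $\D(p,d)$ for some odd prime $p$ and some $d$.
\end{lemma}

\begin{proof}
By generic smoothness there is a nonzero $f \in B$ such that $B[1/f]$ is smooth over $\Z$. By the Nullstellensatz, $B[1/f]$ maps to a number field, and its image is integral away from finitely many primes. Infinitely many primes split completely in this field. Hence there are an odd prime $p$ and a maximal ideal $\m \subset B$ with $B/\m=\Z/p$ at which $B$ is smooth over $\Z$. The $\m$-adic completion of $B$ is then $\widehat B=\Z_p[[t_1,\ldots,t_d]]$ for some $d$. By Krull's intersection theorem, $B$ embeds in $\widehat B$.

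The ring $B$ has only finitely many maximal ideals with residue field $\Z/p$, and $B/\m^3$ is finite. So the automorphisms that preserve $\m$ and act trivially on $B/\m^3$ form a finite index subgroup $\Gamma_0<\Aut(B)$. It acts faithfully on $\widehat B$ by continuous $\Z_p$-algebra automorphisms.

Define an injective homomorphism $\iota \from \widehat B \to \Z_p\ser x$ by $t_j \mapsto px_j$. It sends the maximal ideal into $p\Z_p\ser x$. For $\gamma \in \Gamma_0$ we therefore have $\iota(\gamma t_j) \in px_j+p^3\Z_p\ser x$, so the map $f_\gamma$ with components $\iota(\gamma t_j)/p$ belongs to $\D$. The identity $\iota(\gamma b)=\iota(b)\circ f_\gamma$ holds for $b=t_j$, and hence by continuity for all $b \in \widehat B$. It follows that $\gamma \mapsto f_{\gamma^{-1}}$ is an injective homomorphism $\Gamma_0 \to \D$.
\end{proof}

\subparagraph{Proof of Theorem~\ref{ThmRings}.}
Let $P_1,\ldots,P_s$ be the minimal primes of $B$. They consist of zero divisors, so each $B/P_j$ has characteristic zero. Their intersection is zero, so the finite index subgroup of $\Aut(B)$ that preserves each $P_j$ embeds in $\prod_j\Aut(B/P_j)$. Now apply Lemma~\ref{LemmaEmbed}, Proposition~\ref{PropDiff} and Fact~\ref{FactClosure}. \qed

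\subparagraph{Proof of Theorem~\ref{ThmMain}.}
We may assume that $n \ge 2$. Let $B$ be the ring of complex valued functions on $\Hom(F_n,\SL_2(\C))$ generated by the functions $\rho \mapsto \operatorname{tr}\rho(g)$, $g \in F_n$. It is reduced and torsion free, and it is finitely generated \cite[Proposition~1.4.1]{CS}. The group $\Out(F_n)$ acts on $B$.

We check that the kernel of this action is finite. Choose $\rho$ which projects to an isomorphism from $F_n$ onto a convex cocompact group $H<\PSL_2(\C)$. If $\Phi \in \Aut(F_n)$ acts trivially on $B$, then $\rho$ and $\rho\Phi$ are irreducible representations with the same character, so they are conjugate \cite[Proposition~1.5.2]{CS}. Thus $\Phi$ is induced by an element of the normalizer of $H$. This normalizer is discrete and preserves the convex hull of the limit set, on which $H$ acts cocompactly. It therefore contains $H$ with finite index, and the kernel is finite.

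The subgroup $\IA_n(\Z/3)<\Out(F_n)$ that acts trivially on $H_1(F_n;\Z/3)$ has finite index and is torsion free (see \cite{HM2}). So it embeds in $\Aut(B)$, and Theorem~\ref{ThmRings} and Fact~\ref{FactClosure} complete the proof. \qed

\subparagraph{Proof of Corollary~\ref{CorList}.}
For (1), let $G<\GL_k(K)$ with $K$ of characteristic zero. Let $B$ be the ring of $K$-valued functions on $\Hom(G,\GL_k(K))$ generated by the matrix entries of $\rho(g)$, $g \in G$. It is finitely generated, reduced and torsion free. Evaluating at the inclusion shows that $\Aut(G)$ acts faithfully on $B$.

For (2), suppose first that $S$ is closed of genus at least two. The proof of Theorem~\ref{ThmMain} applies to $\MCG(S)<\Out(\pi_1S)$, using a lift of a Fuchsian representation and the fact that the level three subgroup of $\MCG(S)$ is torsion free. If $S$ has punctures, no boundary, and $\chi(S)<0$, then $\MCG(S)$ embeds in some $\Out(F_n)$. If $S$ has boundary and $\chi(S)<0$, then gluing a twice punctured disc to each boundary component reduces to the previous case. The remaining mapping class groups are linear. See \cite{FM} for these facts.

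For (3), choose generators $b_1,\ldots,b_s$ of the coordinate ring as an algebra over the field. Write the images of the $b_j$ under a finite symmetric generating set of the group as polynomials in $b_1,\ldots,b_s$. The subring $B$ generated by the $b_j$ and the coefficients of these polynomials is invariant, and the group acts faithfully on it.

For (4), the group $E$ embeds in $\Aut(G)\times Q$. \qed

\subparagraph{Proof of Corollary~\ref{CorLimit}.}
For (1), the composed maps $H_1 \to H_i<\Out(F_n)$ form a convergent sequence whose stable kernel is the union of their kernels, and Theorem~\ref{ThmSequences} applies. For (2), apply Theorem~\ref{ThmMain} to a set of defining relations of $\Gamma$.

For (3), let $N<F_r$ be a stable kernel, and let $W_0 \subset N$ be a finite subset with the same solutions. Then $N$ is the intersection of the kernels of all homomorphisms $F_r \to \Out(F_n)$ that kill $W_0$. So there are only countably many $N$. Now enumerate the stable kernels in $\Gamma$ as $N_1,N_2,\ldots$. If the second assertion fails, there is for each $i$ a homomorphism $\rho_i$ that kills none of $N_1,\ldots,N_i$. A convergent subsequence has some $N_j$ as its stable kernel, contradicting Theorem~\ref{ThmSequences}.

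For (4), let $L$ be a limit group that does not contain $F_2$. By Theorem~\ref{ThmSequences} there are homomorphisms $\rho_i \from L \to \Out(F_n)$ with trivial stable kernel. Passing to a subsequence, we may assume that they all induce the same homomorphism $L \to \GL_n(\Z/3)$, whose kernel we call $L_0$. The group $\rho_i(L_0)$ does not contain $F_2$, so it is virtually abelian \cite{BFH1,BFH2,BFH3}. Virtually abelian subgroups of $\IA_n(\Z/3)$ are abelian \cite{HMabelian}. So every $\rho_i(L_0)$ is abelian, and hence so is $L_0$. \qed

\section{Systems of sequences: Reducing Theorem~\ref{ThmBasis} to Proposition~\ref{PropExtension}}
\label{SectionSystems}

A counterexample to Theorem~\ref{ThmBasis} would consist of countably many series together with a sequence of points, along which no single series stays largest. We now set up a language for such data.

Fix a differential valuation ring $V$ and a nonprincipal ultrafilter on $\N$. The members of the ultrafilter are called \emph{large} sets. A function on $\N$ that takes finitely many values on a large set is constant on some large set.

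A \emph{sequence} is an element $a=(a(i))_i$ of $V^\N$, and all operations on sequences are performed pointwise. A sequence is \emph{nonzero} if it is nonzero on a large set. A \emph{family} $a=(a_\nu)$ is a nonempty, countable, indexed collection of sequences. We regard a single sequence as a family with one member. A statement about the members of a family holds \emph{uniformly} if there is \emph{one} large set of $i$ on which it holds for \emph{all} $\nu$. Families that are defined only on a large set are extended to $\N$ arbitrarily.

\begin{definition}\label{DefSystem}
A \emph{system} is a nonempty collection $\A$ of families with the following properties.
\begin{description}
\item[(Union)] The union of two families in $\A$ is in $\A$.
\item[(Substitution)] If $b \in \A$, if $F_\nu \in \Lambda\ser X$ are countably many series, and if $a_\nu=F_\nu(b)$ uniformly, then $a \in \A$.
\item[(Domination)] Each $a \in \A$ has a \emph{dominant member}, meaning a member $a_{\nu_0}$ such that $\abs{a_\nu} \le \abs{a_{\nu_0}}$ uniformly.
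\item[(Division)] If $a \in \A$, if $e \in \A$ is a nonzero sequence, and if $\abs{a_\nu} \le \abs e$ uniformly, then $(a_\nu/e) \in \A$.
\end{description}
The \emph{jet} of a family $a$ is the family $Ja=(\partial^\alpha a_\nu)_{\alpha,\nu}$. A system is \emph{differential} if it contains the jet of each of its families.
\end{definition}

A system is closed only under finite unions. So it may contain every single sequence without containing every family.

\begin{proposition}\label{PropExtension}
Every differential system is contained in a differential system that contains every sequence.
\end{proposition}

\subparagraph{Proof of Theorem~\ref{ThmBasis}.}
If the theorem fails, we can choose inductively $F_1,F_2,\ldots \in S$ and points $y(i) \in V^m$ such that
\begin{equation}\label{EqBad}
\abs{F_{i+1}[y(i)]}>\max_{\nu \le i}\abs{F_\nu[y(i)]} \qquad (i \ge 1).
\end{equation}
The families that are uniformly equal to families of constant sequences form a differential system; here (Domination) holds because the valuation is discrete. Enlarge it to a differential system $\A$ containing every sequence. Then $\A$ contains the jets of the $m$ components of $y$.

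Write $F_\nu=\sum_\mu p^{n(\nu,\mu)}b_{\nu\mu}Y^\mu$, where $b_{\nu\mu} \in V$ and, for each $\nu$, the integers $n(\nu,\mu) \ge 0$ tend to infinity with $\mu$. This expresses $F_\nu[y]$ as a series over $\Lambda$ evaluated on the constant family $b$ and the jets of $y$. So the family $(F_\nu[y])$ is in $\A$, and it has a dominant member $F_{\nu_0}[y]$. Every large set contains some $i \ge \nu_0$, which contradicts \eqref{EqBad}. \qed

\medskip

We record two lemmas about an arbitrary system $\A$.

\begin{lemma}\label{LemmaDerived}
The collection $\A^\partial=\{a : Ja \in \A\}$ is a differential system.
\end{lemma}

\begin{proof}
It contains the sequence $1$, it is closed under unions and jets, and it is contained in $\A$, which gives (Domination). The chain rule gives (Substitution). For (Division), suppose that $a,e \in \A^\partial$, that $e$ is nonzero, and that $\abs{a_\nu} \le \abs e$ uniformly. By \eqref{EqContract} and (Division) in $\A$, the families $(Ja)/e$ and $(Je)/e$ are in $\A$. Repeated use of the identity
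$$\partial_l(f/e)=(\partial_lf)/e-(f/e)\,(\partial_le)/e$$
expresses each $\partial^\alpha(a_\nu/e)$ as an integer polynomial in their members.
\end{proof}

Let $Z$ be a countable set of variables. A \emph{family of series over $\A$} is a countable collection $w=(w_\nu)$, with $w_\nu(i) \in V\ser Z$, such that $w_\nu=F_\nu(b,Z)$ uniformly for some $b \in \A$ and some $F_\nu \in \Lambda\ser{X,Z}$. For a fixed $\nu$, the monomials occurring in $w_\nu(i)$ modulo $p$ then lie in a finite set that does not depend on $i$.

\begin{lemma}[Division of series]\label{LemmaDivision}
Let $w$ be a family of series over $\A$.
\begin{enumerate}
\item There are $\nu_0$ and $\mu_0$ such that the coefficient $e \in \A$ of $Z^{\mu_0}$ in $w_{\nu_0}$ satisfies $\norm{w_\nu} \le \abs e$ uniformly.
\item If $e \in \A$ is any nonzero sequence such that $\norm{w_\nu} \le \abs e$ uniformly, then $(w_\nu/e)$ is a family of series over $\A$.
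\end{enumerate}
\end{lemma}

\begin{proof}
The coefficients of all the $w_\nu$ form a family in $\A$, so (1) is (Domination).

In (2) the point is that the divided coefficients still tend to zero. Write
$$F_\nu=\sum_\mu p^{n(\nu,\mu)}G_{\nu\mu}(X)\,Z^\mu,$$
where $G_{\nu\mu} \in \Lambda\ser X$ and, for each $\nu$, the integers $n(\nu,\mu) \ge 0$ tend to infinity with $\mu$. The family $g_{\nu\mu}=G_{\nu\mu}(b)$ has a dominant member $g_{\nu_1\mu_1}$. Put $n'(\nu,\mu)=\min\{n(\nu,\mu),n(\nu_1,\mu_1)\}$. Then $p^{n'(\nu,\mu)}g_{\nu\mu}$ either is a coefficient of $w_\nu$ or is bounded in absolute value by a coefficient of $w_{\nu_1}$. So the family $h_{\nu\mu}=p^{n'(\nu,\mu)}g_{\nu\mu}/e$ is in $\A$. We have
$$w_\nu/e=\sum_\mu p^{\,n(\nu,\mu)-n'(\nu,\mu)}\,h_{\nu\mu}\,Z^\mu,$$
and the exponents of $p$ tend to infinity with $\mu$.
\end{proof}

\section{Adjoining sequences: Proposition~\ref{PropExtension} when $d=0$}
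\label{SectionBase}

Given a system $\A$, let $\A^+$ consist of the families that are uniformly equal to $(F_\nu(b,c))$, where $b \in \A$, where $c=(c_1,\ldots,c_m)$ is a finite tuple of arbitrary sequences, and where $F_\nu \in \Lambda\ser{X,T_1,\ldots,T_m}$. It contains $\A$ and every sequence. Any system containing $\A$ and every sequence contains $\A^+$. When $d=0$ every system is differential, so the next lemma proves Proposition~\ref{PropExtension} in that case.

\begin{lemma}\label{LemmaPlus}
For every system $\A$, the collection $\A^+$ is a system.
\end{lemma}

\begin{proof}
Properties (Union) and (Substitution) are clear. We prove the following statement about each family $a_\nu=F_\nu(b,c)$ as above:
\begin{description}
\item[$(*)$] There are indices $\nu_1,\ldots,\nu_s$ and a family $(\lambda_{\nu l}) \in \A^+$ such that $a_\nu=\sum_{l=1}^s\lambda_{\nu l}\,a_{\nu_l}$ uniformly.
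\end{description}
This gives (Domination) for $a$, because one of $a_{\nu_1},\ldots,a_{\nu_s}$ is the largest on a large set. It gives (Division) for $a$, because the finitely many sequences $a_{\nu_l}/e$ belong to $\A^+$.

We induct on $m$. For $m=0$, statement $(*)$ follows from (Domination) and (Division) in $\A$; if the dominant member vanishes on a large set then $a$ vanishes uniformly. Suppose now that $m \ge 1$, and let $w_\nu=F_\nu(b,T)$, so that $a_\nu=w_\nu(c)$.

\smallskip
\textbf{Step 1: Normalization.} By Lemma~\ref{LemmaDivision}, either $w$ vanishes uniformly, in which case we are done, or we may divide $w$ by a dominant coefficient. Statement $(*)$ for the divided family implies it for the original one. So we may assume that some member, say $w_0$, has a coefficient equal to $1$.

Modulo $p$, the series $w_0(i)$ is a nonzero polynomial whose exponents are less than some $M$ independent of $i$. Substitute $T_j+T_m^{M^j}$ for $T_j$ when $j<m$, and replace $c_j$ by $c_j-c_m^{M^j}$, so that $a$ is unchanged. Distinct monomials with exponents less than $M$ become monic polynomials in $T_m$ of distinct degrees. Hence $w_0(i)$ is now, modulo $p$, a nonzero scalar times a monic polynomial in $T_m$. Its degree is bounded, so it has a constant value $k$ on a large set. Divide $w$ by the coefficient of the monomial $T_m^k$ in $w_0$, which is a unit. Then
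$$w_0=T_m^k+P+pH,$$
where $P$ has degree less than $k$ in $T_m$. Both $P$ and $H$ are series over $\A$, the latter by Lemma~\ref{LemmaDivision}~(2). After enlarging $b$, we may therefore assume that $F_0$ itself is congruent modulo $p$ to a monic polynomial of degree $k$ in $T_m$.

\smallskip
\textbf{Step 2: Weierstrass division.} Dividing by $F_0$ modulo successive powers of $p$ gives $F_\nu=Q_\nu F_0+R_\nu$ in $\Lambda\ser{X,T}$, where $R_\nu$ has degree less than $k$ in $T_m$. Evaluating at $(b,c)$, we get
\begin{equation}\label{EqWeierstrass}
a_\nu=q_\nu a_0+\sum_{j<k}r_{\nu j}\,c_m^j \qquad\text{uniformly.}
\end{equation}
Here $(q_\nu) \in \A^+$, and the $r_{\nu j}$ are series in $b$ and $c_1,\ldots,c_{m-1}$ only. If $k=0$, or if the $r_{\nu j}$ vanish uniformly, then $(*)$ holds.

\smallskip
\textbf{Step 3: Cramer's rule.} Otherwise, consider the matrix $(r_{\nu j})$, which has $k$ columns, and write $r_\nu$ for its rows. For each $s$, the inductive hypothesis applies to the family of all its $s\times s$ minors. Take the largest $s$ for which a dominant $s\times s$ minor is nonzero, and let that minor use the rows $\nu_1,\ldots,\nu_s$. All larger minors vanish uniformly. By Cramer's rule,
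$$r_\nu=\sum_{l=1}^s\lambda_{\nu l}\,r_{\nu_l} \qquad\text{uniformly,}$$
where each $\lambda_{\nu l}$ is either zero or, up to sign, an $s\times s$ minor divided by the dominant one. By the inductive hypothesis $(\lambda_{\nu l}) \in \A^+$. Now \eqref{EqWeierstrass} gives
$$a_\nu=\sum_l\lambda_{\nu l}\,a_{\nu_l}+\Bigl(q_\nu-\sum_l\lambda_{\nu l}\,q_{\nu_l}\Bigr)a_0 \qquad\text{uniformly,}$$
which proves $(*)$.
\end{proof}

\section{Solving nondegenerate equations}
\label{SectionHensel}

This section concerns elements of $V$ rather than sequences. The derivations $\delta_l$ descend to the residue field $V/pV$. Say that $V$ is \emph{linearly closed} if every operator $\sum_\alpha\ell_\alpha\delta^\alpha$, with finitely many coefficients $\ell_\alpha \in V/pV$ not all zero, is surjective on $V/pV$.

\begin{lemma}\label{LemmaClosure}
Every differential valuation ring is contained in a linearly closed one whose derivations extend the given derivations.
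\end{lemma}

\begin{proof}
Consider a single linear equation over $V/pV$ whose operator is nonzero. Lift it to an equation $Lz=f$ over $V$, where $L$ has finitely many terms, each with a unit coefficient. Let $\delta^{\alpha_0}$ be the highest monomial of $L$ in the degree-lexicographic order. Let $V[\delta]$ be the ring of linear differential operators, and form the left $V[\delta]$-module
$$M=\bigl(V[\delta]\,z\oplus V\bigr)\big/\,V[\delta]\,(Lz-f).$$
The highest term of $\delta^\beta L$ is a unit times $\delta^{\alpha_0+\beta}$. So $M$ is free over $V$, with a basis consisting of the element $\mathbf 1$ of the summand $V$ and the elements $\delta^\gamma z$ with $\gamma \notin \alpha_0+\N^d$. The quotient of the symmetric algebra of $M$ by the relation $\mathbf 1=1$ is therefore a polynomial ring over $V$. It carries commuting derivations extending the $\delta_l$, and in it $Lz=f$. Localizing at $(p)$ and completing gives a differential valuation ring in which the equation has a solution.

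The completion of an increasing union of differential valuation rings is again one, and its residue field is the union of the residue fields. By transfinite iteration we can thus solve all equations over $V/pV$. Repeating this countably many times and completing the union proves the lemma.
\end{proof}

\begin{lemma}[Hensel's lemma]\label{LemmaHensel}
Suppose that $V$ is linearly closed. Let $Z=(Z_\alpha)_{\alpha \in \N^d}$, and let $g \in V\ser Z$ have constant term $g_*$ and linear part $\sum_\alpha g_\alpha Z_\alpha$. Suppose that
$$\max_\alpha\abs{p^{\deg\alpha}g_\alpha}=\abs{p^C} \qquad\text{and}\qquad g_* \in p^{2C+1}V.$$
Then there is $z \in V$ such that $g\bigl((\partial^\alpha z)_\alpha\bigr)=0$ and $\abs{p^Cz} \le \abs{g_*}$.
\end{lemma}

\begin{proof}
If $g_*=0$, take $z=0$. Otherwise let $\eta$ be the power of $p$ with $\abs{p^C\eta}=\abs{g_*}$, so that $p^{C+1}$ divides $\eta$. Substitute $z=\eta u$ and divide by $p^C\eta$. The equation becomes
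$$g_*/(p^C\eta)+Lu+p\,Q(u)=0, \qquad L=\sum_\alpha p^{\deg\alpha-C}g_\alpha\,\delta^\alpha,$$
where the map $Q \from V \to V$ preserves congruences modulo every power of $p$. Modulo $p$, the operator $L$ is nonzero and has finitely many terms, so it is surjective on $V/pV$. If $u$ is a solution modulo $p^N$, then replacing $u$ by $u+p^Nt$ changes the left side by $p^NLt$ modulo $p^{N+1}$. A suitable $t$ therefore gives a solution modulo $p^{N+1}$. Starting with $N=0$ and passing to the limit gives a solution $u \in V$.
\end{proof}

\section{Adjoining jets: Proof of Proposition~\ref{PropExtension}}
\label{SectionStep}

Let $d \ge 1$, and assume that Proposition~\ref{PropExtension} holds for all differential valuation rings with $d-1$ derivations.

We make two reductions. First, let $V \subset V'$ be an extension of differential valuation rings. A differential system over $V$ generates one over $V'$, by allowing changes outside a large set. Conversely, the $V$-valued families in a differential system over $V'$ form a differential system over $V$. By Lemma~\ref{LemmaClosure} we may therefore assume that $V$ is linearly closed. Second, the union of a chain of differential systems is a differential system. By Zorn's lemma it suffices to show that a maximal differential system contains every sequence.

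\paragraph{Standing Notation for Section~\ref{SectionStep}:}
The ring $V$ is linearly closed, $\cS$ is a maximal differential system, and $y$ is a sequence that does not belong to $\cS$. We shall reach a contradiction. Let $\A=\cS^+$. By Lemma~\ref{LemmaPlus} this is a system, though it need not be differential.

A sequence is \emph{infinitesimal} if, for each $C$, it lies in $p^CV$ on a large set. Otherwise it is \emph{appreciable}, and then its absolute value is a positive constant on a large set. We write $a=O(e)$ if there is $C$ such that $\abs{p^Ca} \le \abs e$ on a large set. A \emph{radius} is a sequence whose terms are nonnegative powers of $p$. Radii are killed by the derivations, and every nonzero sequence has the same absolute value as some radius on a large set.

\paragraph{Strategy.}
We consider analytic functions on those balls about the jet of $y$ which also have a center in $\A$. Their values at $y$ will form a differential system larger than $\cS$. The difficulty is (Domination), since a function may be much smaller at $y$ than on the rest of the ball. In that case one of its partial derivatives has a nondegenerate zero $c$ very close to $y$. The inductive hypothesis shows that $c \in \cS$ (Lemma~\ref{LemmaRegular}). So $c$ provides a center for a much smaller ball, on which the order of vanishing is lower (Lemma~\ref{LemmaLower}).

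\subsection{Admissible families}

A radius $\eps$ is \emph{reachable} if $y-c=O(\eps)$ for some sequence $c \in \cS$. The radius $1$ is reachable, and if $\eps$ is reachable then so is $p\eps$. A \emph{center} for $\eps$ is a family $a=(a_\alpha)_{\alpha \in \N^d} \in \A$ such that
$$\partial^\alpha y-a_\alpha \in \eps V \qquad\text{uniformly.}$$
Every reachable radius has a center. Indeed, if $\abs{p^C(y-c)} \le \abs\eps$ on a large set, then by \eqref{EqContract} we may take $a_\alpha=\partial^\alpha c$ when $\deg\alpha \ge C$, and $a_\alpha=\partial^\alpha y$ for the finitely many remaining $\alpha$.

Fix a reachable radius $\eps$, and let $Y=(Y_\alpha)_{\alpha \in \N^d}$. For each $i$ consider the ring
$$R_\eps(i)=V\ser Z, \qquad\text{where}\quad Z_\alpha=\frac{Y_\alpha-\partial^\alpha y(i)}{\eps(i)}.$$
This is the ring of analytic functions bounded by $1$ on the ball of radius $\eps(i)$ about the jet of $y(i)$. We denote its norm by $\norm{\,\cdot\,}_\eps$, and we usually omit the index $i$. It has the following structure.
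\begin{itemize}
\item The total derivative $D_l$ extends $\partial_l$ and sends $Y_\alpha$ to $Y_{\alpha+\ee_l}$. So it sends $Z_\alpha$ to $Z_{\alpha+\ee_l}$, acts on $R_\eps$, and does not increase norms.
\item If $c$ is a sequence with $c-y \in \eps V$, then the substitution $Y_\alpha=\partial^\alpha c$ defines a homomorphism $w \mapsto w[c]$ from $R_\eps$ to $V$. It satisfies $(D_lw)[c]=\partial_l(w[c])$.
\item The \emph{Taylor coefficients} of $w \in R_\eps$ are its coefficients in the variables $Z$. The constant one is $w[y]$. We write $\nabla_\alpha$ for the partial derivative with respect to $Z_\alpha$.
\item If $\abs{\eps'} \le \abs\eps$, there is a \emph{restriction} map $R_\eps \to R_{\eps'}$. It multiplies the Taylor coefficients of degree $k$ by $(\eps'/\eps)^k$, and it commutes with the $D_l$ and with evaluation.
\item If $a$ is a center for $\eps$, the variables $Z^a_\alpha=(Y_\alpha-a_\alpha)/\eps$ are translates of the $Z_\alpha$. So $R_\eps=V\ser{Z^a}$, with the same norm and the same operators $\nabla_\alpha$.
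\end{itemize}

\begin{definition}
Let $\eps$ be reachable, and let $w=(w_\nu)$ be a countable collection with $w_\nu(i) \in R_\eps(i)$. We say that $w$ is \emph{defined over $\A$} if, when written in the variables $Z^a$ for a center $a$, it is a family of series over $\A$. We say that $w$ is an \emph{admissible family of radius $\eps$} if $(D^\beta w_\nu)_{\beta,\nu}$ is defined over $\A$.
\end{definition}

Suppose that $a'$ is a center for a reachable radius $\eps'$ with $\abs{\eps'} \le \abs\eps$. Then
$$Z^a_\alpha=(a'_\alpha-a_\alpha)/\eps+(\eps'/\eps)\,Z^{a'}_\alpha,$$
and the family $((a'_\alpha-a_\alpha)/\eps)$ is in $\A$ by (Division). So both notions are independent of the center and are preserved by restriction.

\begin{lemma}\label{LemmaAdmissible}
Fix a reachable radius $\eps$, and let $w$ be an admissible family of radius $\eps$.
\begin{enumerate}
\item\label{ItemExamples} Every family in $\cS$ is admissible, and so is $(Y_\alpha)$.
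\item\label{ItemOperations} Admissibility is preserved by finite unions, by substitution into countably many series over $\Lambda$, and by passing from $w$ to $(D^\beta w_\nu)$.
\item\label{ItemScale} If $\eta$ is a radius and $\norm{w_\nu}_\eps \le \abs\eta$ uniformly, then $(w_\nu/\eta)$ is admissible.
\item\label{ItemPartial} The family $(\nabla_\alpha w_\nu)$ is admissible.
\item\label{ItemDominant} The family of all Taylor coefficients of all the $w_\nu$ has a dominant member.
\end{enumerate}
\end{lemma}

\begin{proof}
Item (\ref{ItemExamples}) holds because $\cS$ is differential and $Y_\alpha=a_\alpha+\eps Z^a_\alpha$. Item (\ref{ItemOperations}) follows from the chain rule. For (\ref{ItemScale}), apply Lemma~\ref{LemmaDivision}~(2) to $(D^\beta w_\nu)$, and note that $D^\beta(w_\nu/\eta)=(D^\beta w_\nu)/\eta$.

For (\ref{ItemPartial}), we have $D_l\nabla_\alpha=\nabla_\alpha D_l-\nabla_{\alpha-\ee_l}$, where the last term is omitted if $\alpha_l=0$. So each $D^\beta\nabla_\alpha w_\nu$ is an integer combination of members of the family $(\nabla_\gamma D^{\beta'}w_\nu)$, which is defined over $\A$.

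For (\ref{ItemDominant}), we may assume that $w$ does not vanish uniformly. By Lemma~\ref{LemmaDivision} there are $\nu_0$ and a nonzero sequence $e$ such that $\norm{w_\nu}_\eps \le \norm{w_{\nu_0}}_\eps=\abs e$ uniformly, and $w_{\nu_0}/e$ is defined over $\A$. Modulo $p$, this last series is a nonzero polynomial of bounded degree in a fixed finite set of the variables $Z^a$. The same is then true in the translated variables $Z$. So one of a fixed finite set of its Taylor coefficients is a unit, and we may take it to be the same one on a large set.
\end{proof}

\subsection{Nondegenerate zeros belong to $\cS$}

The next lemma is the only place where the inductive hypothesis is used.

\begin{lemma}\label{LemmaRegular}
Let $g$ be an admissible function of radius $\eps$, and let $c$ be a sequence. Suppose that $(c-y)/\eps$ is infinitesimal, that $g[c]=0$ on a large set, and that $(\nabla_\alpha g)[c]$ is appreciable for some $\alpha$. Then $c \in \cS$.
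\end{lemma}

\begin{proof}
\textbf{Step 1: Making the equation linear modulo $p$.}
There is $C \ge 0$ such that $\max_\alpha\abs{(\nabla_\alpha g)[c]}=\abs{p^C}$ on a large set. Put $\ell_\alpha=(\nabla_\alpha g)[c]/p^C$. The radius $\eps'=p^{C+1}\eps$ is reachable, and $c-y \in \eps'V$ on a large set. So we may use $W_\alpha=(Y_\alpha-\partial^\alpha c)/\eps'$ as variables in $R_{\eps'}$. Expanding $g$ about the jet of $c$ gives
$$g \equiv p^{2C+1}\sum_\alpha\ell_\alpha W_\alpha \pmod{p^{2C+2}R_{\eps'}}.$$
By Lemma~\ref{LemmaAdmissible}~(\ref{ItemScale}), the function $h=g/p^{2C+1}$ is admissible of radius $\eps'$. Modulo $p$ it involves only a fixed finite set of variables. So on a large set the polynomial $\ell(\xi)=\sum_\alpha\ell_\alpha\xi^\alpha$, reduced modulo $p$, is nonzero and has constant degree $q$.

We have $D_lW_\alpha=W_{\alpha+\ee_l}$ and $\partial_lV \subset pV$. Therefore
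\begin{equation}\label{EqProlong}
D^\beta h \equiv \sum_{\deg\alpha \le q}\ell_\alpha W_{\alpha+\beta} \pmod p
\qquad\text{and}\qquad (D^\beta h)[c]=0.
\end{equation}
These hold uniformly in $\beta$, because for each $i$ they follow from the case $\beta=0$.

\smallskip
\textbf{Step 2: Choosing a direction.}
We may assume that $\ell_{q\ee_1}$ is a unit on a large set. To see this, fix $q+1$ elements of $\Lambda$ that are distinct modulo $p$. For each $i$ in a large set, the part of $\ell$ of degree $q$ is nonzero modulo $p$ at some point $(1,t_2,\ldots,t_d)$ whose coordinates $t_l$ are among these elements. The same point works on a large set.

Replace $\delta_l$ by $\delta_l-t_l\delta_1$ for $l \ge 2$. In each degree, the monomials $\partial^\alpha$ change by an invertible matrix over $\Lambda$. Jets, centers, the variables $Y,Z,W$ and the operators $D^\beta$ all change by the same matrices. So the notions of differential system and of admissible family are unaffected. In the new basis \eqref{EqProlong} holds with $\ell_{q\ee_1}$ a unit.

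\smallskip
\textbf{Step 3: Applying the inductive hypothesis.}
The system $\cS$ is differential with respect to $\delta_2,\ldots,\delta_d$. By induction it is contained in a system $\T$ which contains every sequence and is differential with respect to $\delta_2,\ldots,\delta_d$. Then $\A \subset \T$. Moreover $\T$ contains the sequences $\partial_1^jc$ for $0 \le j<q$, and hence the family $(\partial^\gamma c)_{\gamma_1<q}$.

Choose a center $a$ for $\eps'$, and put $\zeta_\gamma=(\partial^\gamma c-a_\gamma)/\eps'$. Thus $Z^a=W+\zeta$, and evaluation at $c$ is the substitution $Z^a=\zeta$. By (Division), the family $(\zeta_\gamma)_{\gamma_1<q}$ is in $\T$. (If $q=0$, these families are empty and should be ignored.)

\smallskip
\textbf{Step 4: Solving for the remaining derivatives.}
Write $D^\beta h$ in the variables $Z^a$, and let $s_\beta$ be its constant term. Since $h$ is admissible, $(s_\beta) \in \A$. By \eqref{EqProlong} and Lemma~\ref{LemmaDivision}~(2),
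$$D^\beta h=s_\beta+\sum_{\deg\alpha \le q}\ell_\alpha Z^a_{\alpha+\beta}+pH_\beta(Z^a),$$
where $(H_\beta)$ is a family of series over $\A$. Evaluating at $c$, we obtain, uniformly in $\beta$,
\begin{equation}\label{EqRecursion}
\zeta_{\beta+q\ee_1}=-\ell_{q\ee_1}^{-1}\Bigl(s_\beta+\sum_{\substack{\deg\alpha \le q\\ \alpha \ne q\ee_1}}\ell_\alpha\,\zeta_{\alpha+\beta}+pH_\beta(\zeta)\Bigr).
\end{equation}

Choose $b \in \T$ containing $\ell_{q\ee_1}^{-1}$, the $\ell_\alpha$ with $\deg\alpha \le q$, the $s_\beta$, the $\zeta_\gamma$ with $\gamma_1<q$, and a family used to define $(H_\beta)$. Every $\alpha$ in the sum in \eqref{EqRecursion} has $\alpha_1<q$. So \eqref{EqRecursion} says that $U_\gamma=\zeta_\gamma$ solves, for $X=b$, a set of equations
\begin{equation}\label{EqFixed}
U_\gamma=P_\gamma(X,U)+p\,Q_\gamma(X,U) \qquad (\gamma_1 \ge q).
\end{equation}
Here $P_\gamma,Q_\gamma \in \Lambda\ser{X,U}$, and $P_\gamma$ involves only those $U_{\gamma'}$ with $\gamma'_1<\gamma_1$.

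For any values of $X$ in a $p$-adically complete $\Lambda$-algebra, \eqref{EqFixed} has exactly one solution in that algebra. Indeed, a solution modulo $p^N$ determines all the terms $pQ_\gamma$ modulo $p^{N+1}$, and these determine a unique solution modulo $p^{N+1}$ by recursion on $\gamma_1$. Let $(F_\gamma)$ be the solution in $\Lambda\ser X$. By uniqueness in $V$, we have $\zeta_\gamma=F_\gamma(b)$ uniformly for $\gamma_1 \ge q$.

Thus $\zeta \in \T$, and so $Jc=a+\eps'\zeta \in \T$. By Lemma~\ref{LemmaDerived}, applied with all $d$ derivations, $\T^\partial$ is a differential system. It contains $\cS$ and $c$. Since $\cS$ is maximal, $c \in \cS$.
\end{proof}

\subsection{Lowering the order of vanishing}

\begin{lemma}\label{LemmaLower}
Let $w$ be an admissible family of radius $\eps$. There are a reachable radius $\eps'$ with $\abs{\eps'} \le \abs\eps$ and an index $\nu_0$ such that
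$$\norm{w_\nu}_{\eps'} \le \abs{w_{\nu_0}[y]} \qquad\text{uniformly.}$$
\end{lemma}

\begin{proof}
Write $w_\nu=\sum_\mu w_{\nu\mu}Z^\mu$. By Lemma~\ref{LemmaAdmissible}~(\ref{ItemDominant}) there is a dominant Taylor coefficient $e$. If $e$ vanishes on a large set, there is nothing to prove. Otherwise define the \emph{order} of $w$ to be the least $k$ such that $w_{\nu\mu}/e$ is appreciable for some $\nu$ and some $\mu$ of degree $k$. The order is at most the degree of any dominant coefficient. We induct on the order. Dividing $w$ by a radius, as in Lemma~\ref{LemmaAdmissible}~(\ref{ItemScale}), we may assume that $e$ is a unit.

\smallskip
\textbf{Case 1: $k=0$.} There are $\nu_1$ and $C$ such that $\abs{w_{\nu_1}[y]}=\abs{p^C}$ on a large set. Restrict $w$ to the radius $\eps'=p^C\eps$. All Taylor coefficients of positive degree now lie in $p^CV$. If one of them is dominant, then so is $w_{\nu_1}[y]$. In any case some coefficient of degree zero is dominant, as required.

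\smallskip
\textbf{Case 2: $k \ge 1$.} Choose $\nu$ and $\mu$ of degree $k$ such that $w_{\nu\mu}$ is appreciable, and write $Z^\mu=Z^{\mu'}Z_\alpha$. The function $g=\nabla^{\mu'}w_\nu$ is admissible by Lemma~\ref{LemmaAdmissible}~(\ref{ItemPartial}), and
$$g[y]=\mu'!\,w_{\nu\mu'}, \qquad (\nabla_\alpha g)[y]=\mu!\,w_{\nu\mu}.$$
The first of these is infinitesimal, by minimality of $k$. The second is appreciable, because $\mu!$ is a fixed nonzero integer and $V$ has characteristic zero.

So Lemma~\ref{LemmaHensel} applies to $g(i)$, with a single constant $C$, for all $i$ in a large set. It gives a sequence $z=O(w_{\nu\mu'})$ such that $c=y+\eps z$ satisfies $g[c]=0$ on a large set. Since $z$ is infinitesimal, $(\nabla_\alpha g)[c]$ differs infinitesimally from $(\nabla_\alpha g)[y]$, and so it is appreciable. By Lemma~\ref{LemmaRegular}, $c \in \cS$.

Since $y \notin \cS$, the sequence $z$ is nonzero, and hence so is $w_{\nu\mu'}$. Let $\eta$ be a radius with $\abs\eta=\abs{w_{\nu\mu'}}$ on a large set. Then $y-c=O(\eps\eta)$, so the radius $\eps\eta$ is reachable. Restrict $w$ to this radius. Every Taylor coefficient of degree at least $k$ now has absolute value at most $\abs\eta^k$. The coefficient $\eta^{k-1}w_{\nu\mu'}$, which has degree $k-1$, has absolute value exactly $\abs\eta^k$. Hence some coefficient of degree less than $k$ is dominant. The restricted family has order less than $k$, and the inductive hypothesis applies to it.
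\end{proof}

\subsection{Conclusion of the proof}

Let $\B$ be the collection of families that are uniformly equal to $(w_\nu[y])$ for some admissible family $w$ of some reachable radius. We show that $\B$ is a differential system.

Any two reachable radii are comparable on a large set, so any two admissible families can be restricted to a common reachable radius. Lemma~\ref{LemmaAdmissible}~(\ref{ItemOperations}) then shows that $\B$ satisfies (Union) and (Substitution) and is closed under jets. Lemma~\ref{LemmaLower} gives (Domination).

For (Division), let $a_\nu=w_\nu[y]$ and $e=v[y]$, where $w$ and $v$ are admissible, $e$ is nonzero, and $\abs{a_\nu} \le \abs e$ uniformly. Apply Lemma~\ref{LemmaLower} to the union of $w$ and $v$. This gives a reachable radius $\eps$ such that
$$\norm{w_\nu}_\eps \le \abs e \qquad\text{and}\qquad \norm v_\eps \le \abs e \qquad\text{uniformly.}$$
Dividing $w$ and $v$ by a common radius does not change $a_\nu/e$, so we may assume that $e$ is a unit. After restriction to the radius $p\eps$ we have $v=e+pr$, where $r$ is defined over $\A$ by Lemma~\ref{LemmaDivision}~(2). Hence
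$$v^{-1}=\sum_{j \ge 0}(-p)^j\,e^{-1-j}\,r^j$$
belongs to $R_{p\eps}$ and is defined over $\A$. Each $D^\beta(v^{-1})$ is an integer polynomial in $v^{-1}$ and the $D^\gamma v$, so $v^{-1}$ is admissible. Thus $(w_\nu v^{-1})$ is admissible, and its value at $y$ is $(a_\nu/e)$. This proves (Division).

By Lemma~\ref{LemmaAdmissible}~(\ref{ItemExamples}), the differential system $\B$ contains both $\cS$ and $y$. This contradicts the maximality of $\cS$. Proposition~\ref{PropExtension} follows, and with it Theorems~\ref{ThmBasis}, \ref{ThmRings} and~\ref{ThmMain}. \qed

\begin{thebibliography}{BMRo97}

\bibitem[AGHW26]{AGHW} N.~Andrew, Y.~Guerch, C.~Horbez and R.~D. Wade, \emph{Finiteness properties of centralisers in $\mathrm{Out}(F_N)$ and automorphisms of free-by-cyclic groups}, arXiv:2611.04581.

\bibitem[ADH17]{ADH} M.~Aschenbrenner, L.~van den Dries and J.~van der Hoeven, \emph{Asymptotic differential algebra and model theory of transseries}, Ann. of Math. Studies 195, Princeton University Press, 2017.

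\bibitem[BL83]{BL} H.~Bass and A.~Lubotzky, \emph{Automorphisms of groups and of schemes of finite type}, Israel J. Math. \textbf{44} (1983), 1--22.

\bibitem[BMRe99]{BMRe} G.~Baumslag, A.~Myasnikov and V.~Remeslennikov, \emph{Algebraic geometry over groups I. Algebraic sets and ideal theory}, J. Algebra \textbf{219} (1999), 16--79.

\bibitem[BMRo97]{BMRo} G.~Baumslag, A.~Myasnikov and V.~Roman'kov, \emph{Two theorems about equationally Noetherian groups}, J. Algebra \textbf{194} (1997), 654--664.

\bibitem[Bel06]{Bell} J.~P. Bell, \emph{A generalised Skolem--Mahler--Lech theorem for affine varieties}, J. London Math. Soc. \textbf{73} (2006), 367--379.

\bibitem[BFH00]{BFH1} M.~Bestvina, M.~Feighn and M.~Handel, \emph{The Tits alternative for $\mathrm{Out}(F_n)$ I: Dynamics of exponentially-growing automorphisms}, Ann. of Math. \textbf{151} (2000), 517--623.

\bibitem[BFH04]{BFH3} M.~Bestvina, M.~Feighn and M.~Handel, \emph{Solvable subgroups of $\mathrm{Out}(F_n)$ are virtually abelian}, Geom. Dedicata \textbf{104} (2004), 71--96.

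\bibitem[BFH05]{BFH2} M.~Bestvina, M.~Feighn and M.~Handel, \emph{The Tits alternative for $\mathrm{Out}(F_n)$ II: A Kolchin type theorem}, Ann. of Math. \textbf{161} (2005), 1--59.

\bibitem[Bry77]{Bryant} R.~M. Bryant, \emph{The verbal topology of a group}, J. Algebra \textbf{48} (1977), 340--346.

\bibitem[CX18]{CX} S.~Cantat and J.~Xie, \emph{Algebraic actions of discrete groups: the $p$-adic method}, Acta Math. \textbf{220} (2018), 239--295.

\bibitem[CL11]{CL} R.~Cluckers and L.~Lipshitz, \emph{Fields with analytic structure}, J. Eur. Math. Soc. \textbf{13} (2011), 1147--1223.

\bibitem[CS83]{CS} M.~Culler and P.~B. Shalen, \emph{Varieties of group representations and splittings of $3$-manifolds}, Ann. of Math. \textbf{117} (1983), 109--146.

\bibitem[DD88]{DvdD} J.~Denef and L.~van den Dries, \emph{$p$-adic and real subanalytic sets}, Ann. of Math. \textbf{128} (1988), 79--138.

\bibitem[FM12]{FM} B.~Farb and D.~Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.

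\bibitem[FP92]{FP} E.~Formanek and C.~Procesi, \emph{The automorphism group of a free group is not linear}, J. Algebra \textbf{149} (1992), 494--499.

\bibitem[GH19]{GH} D.~Groves and M.~Hull, \emph{Homomorphisms to acylindrically hyperbolic groups I: Equationally noetherian groups and families}, Trans. Amer. Math. Soc. \textbf{372} (2019), 7141--7190.

\bibitem[GHL21]{GHL} D.~Groves, M.~Hull and H.~Liang, \emph{Homomorphisms to $3$-manifold groups}, preprint, 2021.

\bibitem[Gub86]{Guba} V.~S. Guba, \emph{Equivalence of infinite systems of equations in free groups and semigroups to finite subsystems}, Mat. Zametki \textbf{40} (1986), 321--324.

\bibitem[HM13]{HM2} M.~Handel and L.~Mosher, \emph{Subgroup decomposition in $\mathrm{Out}(F_n)$, Part II: A relative Kolchin theorem}, arXiv preprint, 2013.

\bibitem[HM20a]{HM} M.~Handel and L.~Mosher, \emph{Subgroup decomposition in $\mathrm{Out}(F_n)$}, Mem. Amer. Math. Soc. \textbf{264} (2020), no.~1280.

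\bibitem[HM20b]{HMabelian} M.~Handel and L.~Mosher, \emph{Virtually abelian subgroups of $\mathrm{IA}_n(\Z/3)$ are abelian}, Michigan Math. J. \textbf{69} (2020), 465--485.

\bibitem[Kol73]{Kolchin} E.~R. Kolchin, \emph{Differential algebra and algebraic groups}, Academic Press, 1973.

\bibitem[KV24]{KV} M.~Kudlinska and M.~Valiunas, \emph{Free-by-cyclic groups are equationally Noetherian}, preprint, 2024.

\bibitem[RW19]{RW} C.~Reinfeldt and R.~Weidmann, \emph{Makanin--Razborov diagrams for hyperbolic groups}, Ann. Math. Blaise Pascal \textbf{26} (2019), 119--208.

\bibitem[Rit50]{Ritt} J.~F. Ritt, \emph{Differential algebra}, Amer. Math. Soc. Colloq. Publ. 33, 1950.

\bibitem[Sca00]{Scanlon} T.~Scanlon, \emph{A model complete theory of valued $D$-fields}, J. Symbolic Logic \textbf{65} (2000), 1758--1784.

\bibitem[Sel09]{Sela} Z.~Sela, \emph{Diophantine geometry over groups VII: The elementary theory of a hyperbolic group}, Proc. London Math. Soc. \textbf{99} (2009), 217--273.

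\end{thebibliography}

\end{document}
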